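\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{re}[thm]{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lc}{\operatorname{lc}}

\begin{document}

\title[No long factors divide short polynomials]{No long factors divide
short polynomials of bounded individual degree in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove the sparse factor conjecture over every field of positive
  characteristic. If a nonzero polynomial over a field of
  characteristic $p$ has $s$ terms and degree at most $d$ in each
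  variable, then each of its factors has at most $s^{\mu}$ terms. The
  exponent $\mu$ depends only on $d$ and $p$, and for fixed $p$ it is
  polynomial in~$d$. The known general bound, $s^{O(d^2\log n)}$, grows
  with the number $n$ of variables. It follows that, for fixed $d$ and
  $p$, such polynomials over finite fields can be factored in
  deterministic polynomial time. The main tool is a bound for the
  product of two complementary factors after each has been cut down to
  one residue class of exponents. In characteristic zero we obtain only
  a partial result.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial in many variables is usually stored as the list of its
terms, and the length of that list is then the relevant measure of its
size. This measure is easy to control under sums and products, but not
under passing to factors. Von zur Gathen and Kaltofen \cite{GK85} gave a
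randomised factoring algorithm whose running time depends on the number
of terms of the factors, and they asked how large that number can be.
Their example
\[
  \prod_{i=1}^n (x_i^d-1)
  =\prod_{i=1}^n (x_i-1)\cdot\prod_{i=1}^n (1+x_i+\cdots+x_i^{d-1})
\]
has $s=2^n$ terms and a factor with $s^{\log_2 d}$ terms. For fixed $d$
this growth is polynomial. The \emph{sparse factor conjecture} of
Volkovich \cite{Vol17}, see also \cite{BSV20}, says that this is always
so: if $f$ has $s$ terms and degree at most $d$ in each variable, then
every factor of $f$ has at most $s^{\mu(d)}$ terms, however many
variables there are.

The conjecture is elementary for $d=1$ and was proved for $d=2$ in
\cite{Vol17}. For general $d$, Bhargava, Saraf and Volkovich
\cite{BSV20} proved the bound $s^{O(d^2\log n)}$ over every field, and
derived a deterministic factoring algorithm that runs in
quasi-polynomial time. They count lattice points in the Newton polytope,
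and they show by an example that such a count cannot avoid the factor
$\log n$. Bisht and Saxena \cite{BS22} removed that factor for symmetric
polynomials, and Bisht and Volkovich \cite{BV22} proved a
quasi-polynomial bound for quotients by multilinear polynomials. Chuyoon
and Shpilka \cite{CS26} find, in deterministic polynomial time, those
divisors that happen to be short. To our knowledge, the conjecture was
not known over any field, not even over~$\FF_2$.

We prove it over every field of characteristic $p>0$, with
$\mu\leq (2d)^{6p\ln p}$ (Theorem~\ref{thm:Factors}). Over each such
field the bound therefore has the form $s^{\operatorname{poly}(d)}$. The
proof also produces a short list of possible exponents for the factors,
and this gives a deterministic polynomial-time factoring algorithm over
finite fields, for fixed $d$ and $p$ (Theorem~\ref{thm:Algorithm}). Both
results rest on Proposition~\ref{prop:Classes}, which concerns the parts
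of the factors that lie in one residue class of exponents. Our exponent
depends on $p$, and we do not settle the conjecture in characteristic
zero. Section~\ref{sec:zero} contains what we can prove there.

Our argument resembles the method of Draisma, Kahle and Wiersig
\cite{DKW21} for excluding short polynomials from determinantal ideals.
They sort the terms of a polynomial by their exponents in one row of the
matrix. Each resulting piece is an instance of the same problem in
smaller rank, so the length of their induction, and with it their bound,
does not depend on the size of the matrix. Their description of the
extremal cases also reflects that $p$-th powers preserve the number of
terms. For principal ideals, we sort terms
according to one base-$p$ digit of all exponents at once. The pieces of
two factors then form a factorisation in which, after rescaling, all
degrees have dropped by a factor $p$. The induction thus has about
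$\log_p d$ steps, for any $n$. In \cite{DKW21} a single step is
controlled by a theorem on very general subspaces. No genericity is
available for factors, and its role is taken by the Frobenius
identity~\eqref{eq:Key}. The idea of recovering a lattice point by
rounding an average of exponents of $f$ comes from \cite{BSV20}.

\subsection*{Notation and conventions}

Outside Section~\ref{sec:zero}, $K$ is an arbitrary field of
characteristic $p>0$, and polynomials lie in $K[x_1,\ldots,x_n]$. The
\emph{support} $\supp u\subseteq\ZZ^n$ is the set of exponents of the
terms of $u$, and $\|u\|:=|\supp u|$. The \emph{individual degree} of
$u$ is $\max_i\deg_{x_i}u$. Factors need not be irreducible. For
$A\subseteq\ZZ^n$ we write $r\cdot A:=\{ra\mid a\in A\}$ for the dilate,
and $A^{+r}:=A+\cdots+A$ for the sumset with $r$ summands.

For $b\in\ZZ^n$ and $m\geq1$, let $u[b,m]$ be the sum of the terms of
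$u$ whose exponent is congruent to $b$ modulo $m$ in every coordinate.
If all exponents of $u$ are congruent to $c$ modulo $m$, then for every
polynomial $v$
\begin{equation}\label{eq:Class}
  (uv)[c+b,m]=u\cdot v[b,m].
\end{equation}
If $q$ is a power of $p$, then
\begin{equation}\label{eq:Frob}
  \supp (u^q)=q\cdot\supp u.
\end{equation}

Given an integer $d\geq1$, let $k$ be the least integer with $p^k>d$,
and put
\[
  L:=\lceil 2p\ln(2d^2)\rceil,\qquad N:=p^L,\qquad
  \mu=\mu(d,p):=pk^2N.
\]
We have $k\leq 2^{k-1}\leq d$ and $N\leq p(2d^2)^{2p\ln p}$, and hence
\[
  \mu\leq p^2d^2(2d)^{4p\ln p}\leq(2d)^{6p\ln p}.
\]

\section{No long products arise from residue classes of factors}
\label{sec:classes}

For a finite nonempty set $S\subseteq\ZZ^n$, consider the set of rounded
averages
\[
  B(S):=\Bigl\{a\in\ZZ^n \Bigm|
  \Bigl\|a-\frac{\sigma_1+\cdots+\sigma_N}{N}\Bigr\|_\infty<\frac12
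  \text{ for some }\sigma_1,\ldots,\sigma_N\in S\Bigr\}.
\]
It contains $S$. Each tuple $(\sigma_1,\ldots,\sigma_N)$ accounts for at
most one point $a$, so $|B(S)|\leq|S|^N$. We show that certain products
built from a factorisation of $f$ are supported in $B(\supp f)$.

\begin{prop}\label{prop:Classes}
  Let $f=gh$ be nonzero and of individual degree at most $d$. Let
  $b,c\in\ZZ^n$, and put $g_j:=g[b,p^j]$ and $h_j:=h[c,p^j]$. Then for
  $j=0,\ldots,k-1$ the supports of $g_jh_j$ and of $g_{j+1}h_j$ are
  contained in $B(\supp f)$. In particular, each of these polynomials
  has at most $\|f\|^N$ terms.
\end{prop}

\begin{re}
  Every lattice point in the Newton polytope of $f$ is the rounded
  average of $O(d^2\log n)$ exponents of $f$; this is the approximate
  Carath\'eodory theorem used in \cite{BSV20}. The proposition replaces
  that number by one that is independent of $n$. It does so only for the
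  exponents that actually occur in the two products, and its proof uses
  the coefficients as well as the polytope.
\end{re}

The proof has an algebraic half and a combinatorial half, and we begin
with the latter. Its hypothesis says that every point is an average of
$p$ points, one of which is a step closer to $A_0$.

\begin{lm}\label{lm:Average}
  Let $A_0,\ldots,A_k\subseteq\{0,\ldots,d\}^n$, with $A_0$ nonempty.
  Suppose that
  \begin{equation}\label{eq:Average}
    p\cdot A_j\subseteq A_j^{+(p-1)}+A_{j-1}
    \qquad\text{for } j=1,\ldots,k.
  \end{equation}
  Then $A_j\subseteq B(A_0)$ for all $j$.
\end{lm}

\begin{proof}
  The case $j=0$ is clear, so let $a\in A_j$ with $j\geq1$. For a word
  $\omega$ in the letters $1,\ldots,p$, let $z(\omega)$ be the number of
  occurrences of the letter $p$. We assign to every word a point
  \[
    a_\omega\in A_{\max(j-z(\omega),\,0)}
  \]
  in such a way that the empty word receives $a$, and
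  \[
    a_\omega=\tfrac1p\,(a_{\omega1}+\cdots+a_{\omega p})
  \]
  for all $\omega$. This is done by induction on the length. If
  $z(\omega)<j$, then \eqref{eq:Average} supplies points
  $a_{\omega1},\ldots,a_{\omega(p-1)}\in A_{j-z(\omega)}$ and
  $a_{\omega p}\in A_{j-z(\omega)-1}$ with the required average. If
  $z(\omega)\geq j$, then we take all $p$ points equal to $a_\omega$.

  It follows that $a$ is the average of the $N=p^L$ points $a_\omega$
  with $\omega$ of length $L$. Call such a word \emph{unfinished} if
  $z(\omega)\leq j-1$. The fraction of unfinished words is at most
  \[
    \frac1{p^L}\sum_{\omega\in\{1,\ldots,p\}^L}2^{\,j-1-z(\omega)}
    =2^{j-1}\Bigl(1-\frac1{2p}\Bigr)^{L}
    <d\,e^{-L/(2p)}\leq\frac1{2d}.
  \]
  For each unfinished word, replace $a_\omega$ by an arbitrary point of
  $A_0$. Each replacement changes every coordinate of that point by at
  most $d$, so every coordinate of the average changes by less than
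  $1/2$. All $N$ points now lie in $A_0$, and therefore $a\in B(A_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Classes}]
  Write
  \[
    F_j:=g_jh_j,\qquad U_j:=g_{j+1}h_j,
  \]
  so that $F_0=f$. Put $A_0:=\supp f$ and $A_{j+1}:=\supp U_j$ for
  $j=0,\ldots,k-1$. Since $\deg_{x_i}g+\deg_{x_i}h\leq d$ for every $i$,
  all these sets lie in $\{0,\ldots,d\}^n$. By Lemma~\ref{lm:Average},
  it is enough to show that $\supp F_j\subseteq A_j$ and that
  \eqref{eq:Average} holds.
  \medskip

  \noindent{\bf Part 1: the support of $F_j$ lies in $A_j$.}
  For $j=0$ this is the definition of $A_0$. All exponents of $g_{j+1}$
  are congruent to $b$ modulo $p^{j+1}$, so \eqref{eq:Class} gives
  \[
    U_j[b+c,p^{j+1}]=g_{j+1}\cdot h_j[c,p^{j+1}]=g_{j+1}h_{j+1}=F_{j+1}.
  \]
  Thus $F_{j+1}$ is a sum of some of the terms of $U_j$, and its support
  lies in $A_{j+1}$.
  \medskip

  \noindent{\bf Part 2: the averaging property.}
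  Consider the product
  \[
    U_j^{p-1}F_j=\bigl(h_j^{p}\,g_{j+1}^{p-1}\bigr)\cdot g_j.
  \]
  The exponents of $h_j$ are congruent to $c$ modulo $p^j$. By
  \eqref{eq:Frob}, those of $h_j^p$ are therefore congruent to $pc$
  modulo the higher power $p^{j+1}$. The exponents of $g_{j+1}^{p-1}$
  are congruent to $(p-1)b$ modulo $p^{j+1}$. So all exponents of the
  factor in parentheses are congruent to $pc+(p-1)b$ modulo $p^{j+1}$,
  and \eqref{eq:Class} yields
  \begin{equation}\label{eq:Key}
    \bigl(U_j^{p-1}F_j\bigr)[pb+pc,\,p^{j+1}]
    =h_j^{p}\,g_{j+1}^{p-1}\cdot g_j[b,p^{j+1}]
    =h_j^p\,g_{j+1}^p=U_j^{p}.
  \end{equation}
  In particular, every term of $U_j^p$ is a term of $U_j^{p-1}F_j$.
  Using \eqref{eq:Frob} once more, and then Part~1, we obtain
  \[
    p\cdot A_{j+1}=\supp(U_j^p)\subseteq\supp(U_j^{p-1}F_j)
    \subseteq A_{j+1}^{+(p-1)}+A_j,
  \]
  which is \eqref{eq:Average}.
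\end{proof}

\begin{re}
  For $p=2$ and $j=0$, identity \eqref{eq:Key} says that the rational
  function $U_0/f$ is fixed by a Cartier operator. Fixed points of this
  kind, in the form of logarithmic derivatives of factors, underlie
  Niederreiter's algorithm for univariate polynomials \cite{Nie93}.
\end{re}

\section{No long factors divide short polynomials}
\label{sec:factors}

Applying Proposition~\ref{prop:Classes} to one digit after another, we
can descend from a factor to a single one of its terms.

\begin{thm}\label{thm:Factors}
  Let $K$ be a field of characteristic $p>0$, and let
  $f\in K[x_1,\ldots,x_n]$ be a nonzero polynomial with $s$ terms and of
  individual degree at most $d$. Then every factor of $f$ has at most
  $s^{\mu}$ terms, where $\mu=\mu(d,p)\leq(2d)^{6p\ln p}$. More
  precisely, with $B:=B(\supp f)$, the set
  \[
    \Sigma_d(f):=B^{+k}+\sum_{i=0}^{k-1}p^i\cdot B^{+(p-1)k}
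  \]
  has at most $s^\mu$ elements and contains a translate of the support
  of every factor of~$f$.
\end{thm}

\begin{re}\label{re:Lower}
  No exponent smaller than $(p-1)\lfloor\log_p d\rfloor$ is possible.
  This follows from a variant of an example in \cite{BSV20}. Let
  $\ell:=x_1+\cdots+x_n$ and $q:=p^e\leq d$. Then $\ell^q$ has $n$
  terms, whereas its factor
  $\ell^{q-1}=\prod_{i<e}(\ell^{p-1})^{p^i}$ has
  $\binom{n+p-2}{p-1}^e$ terms, which is of order $n^{(p-1)e}$ as
  $n\to\infty$. For fixed $p$, the best exponent thus lies between a
  logarithmic and a polynomial function of $d$. We do not know its order
  of growth.
\end{re}

In the language of \cite{DKW21}, the theorem excludes short polynomials
of small degree from principal ideals.

\begin{cor}\label{cor:Ideal}
  If $g\in K[x_1,\ldots,x_n]$ has $t\geq1$ terms, then every nonzero
  polynomial of individual degree at most $d$ in the ideal $(g)$ has at
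  least $t^{1/\mu(d,p)}$ terms.
\end{cor}

\begin{proof}[Proof of the corollary]
  If such a polynomial has $s$ terms, then $t\leq s^{\mu}$ by
  Theorem~\ref{thm:Factors}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Factors}]
  An element of $\Sigma_d(f)$ is determined by $k+(p-1)k^2\leq pk^2$
  elements of $B$. As $|B|\leq s^N$, we get $|\Sigma_d(f)|\leq s^\mu$.
  Now let $f=gh$.
  \medskip

  \noindent{\bf Part 1: $g$ is a quotient of short polynomials.}
  Choose $b\in\supp g$ and $c\in\supp h$, and define $g_j$ and $h_j$ as
  in Proposition~\ref{prop:Classes}. By this choice, all $g_j$ and $h_j$
  are nonzero. We have $g_0=g$. Moreover $g_k$ is a single term, because
  distinct points of $\{0,\ldots,d\}^n$ are incongruent modulo $p^k$.
  Put
  \[
    F:=\prod_{j=0}^{k-1}g_jh_j,\qquad
    U:=\prod_{j=0}^{k-1}g_{j+1}h_j.
  \]
  These polynomials are nonzero, and their supports lie in $B^{+k}$ by
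  the proposition. Comparing the two products factor by factor, we find
  \begin{equation}\label{eq:Telescope}
    g\,U=g_k\,F.
  \end{equation}

  \noindent{\bf Part 2: removing the denominator.}
  Let $q:=p^k$. Multiplying \eqref{eq:Telescope} by $U^{q-1}$, and using
  $q-1=(p-1)(1+p+\cdots+p^{k-1})$, we obtain
  \[
    g\,U^q=g_k\,F\,\prod_{i=0}^{k-1}\bigl(U^{p-1}\bigr)^{p^i}.
  \]
  By \eqref{eq:Frob}, the support of the right-hand side lies in
  $b+\Sigma_d(f)$. By Lemma~\ref{lm:Separate} below, the support of the
  left-hand side contains $qa+\supp g$ for any $a\in\supp U$. Hence
  $\Sigma_d(f)$ contains a translate of $\supp g$.
\end{proof}

\begin{lm}\label{lm:Separate}
  Let $q$ be a power of $p$, let $g$ have individual degree less than
  $q$, and let $u$ be any polynomial. Then
  $\supp(gu^q)=\supp g+q\cdot\supp u$ and $\|gu^q\|=\|g\|\,\|u\|$.
\end{lm}

\begin{proof}
  By \eqref{eq:Frob}, the product of a term of $g$ and a term of $u^q$
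  has exponent $a+qa'$ with $a\in\supp g$ and $a'\in\supp u$. Since
  $a\in\{0,\ldots,q-1\}^n$, division with remainder recovers $a$ and
  $a'$ from this exponent. So no two such products are combined.
\end{proof}

\begin{re}
  Writing $1/u$ as $u^{q-1}/u^q$ is a standard device for power series
  in characteristic $p$; see for instance \cite{Fur67}. When the
  cofactor is already known to be short, this device alone gives a
  better bound. If $f=gh$ is nonzero and $g$ has individual degree less
  than $q=p^e$, then $gh^q=fh^{q-1}$ and Lemma~\ref{lm:Separate} show
  that
  \[
    \|g\|\leq\|f\|\,\|h\|^{(p-1)e-1}.
  \]
  The example in Remark~\ref{re:Lower} attains this bound up to a
  constant depending on $q$. The purpose of
  Proposition~\ref{prop:Classes} is to supply a short denominator when
  nothing is known about either factor.
\end{re}

\section{No randomness is needed to factor short polynomials}
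\label{sec:algorithm}

We now let $K=\FF_{p^r}$, given by an irreducible polynomial of degree
$r$ over $\FF_p$. Polynomials are read and written as lists of terms.

\begin{thm}\label{thm:Algorithm}
  Fix $p$ and $d$. There is a deterministic algorithm which, given a
  nonzero $f\in\FF_{p^r}[x_1,\ldots,x_n]$ with at most $s$ terms and of
  individual degree at most $d$, computes the irreducible factors of $f$
  and their multiplicities in time polynomial in $n$, $s$ and~$r$.
\end{thm}

That bounds on the number of terms of factors lead to deterministic
algorithms was shown in \cite{BSV20}, and we follow that paper in
passing to two variables and recursing on a leading coefficient. The
explicit set in Theorem~\ref{thm:Factors} allows a short direct
argument. The only outside result we use is that a bivariate polynomial
over $\FF_{p^r}$ can be factored deterministically in time polynomial in
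its degree, $p$ and $r$ \cite{Len85}.

\begin{proof}[Proof of Theorem~\ref{thm:Algorithm}]
  For $n=0$ there is nothing to do. Otherwise write $y:=x_n$, and let
  $\lc$ denote the leading coefficient with respect to $y$. The
  polynomial $\lc(f)$ has $n-1$ variables, at most $s$ terms and
  individual degree at most $d$. We factor it by one recursive call. It
  suffices to show that the remaining work takes polynomial time.
  \medskip

  \noindent{\bf Part 1: division and substitution.}
  The polynomial $P:=\lc(f)f$ has at most $s^2$ terms and individual
  degree at most $2d$. Compute the set $\Sigma:=\Sigma_{2d}(P)$ from its
  definition, and put $M:=|\Sigma|\leq s^{2\mu(2d,p)}$. Every factor of
  $P$ has at most $M$ terms.

  If $v$ is a factor of $P$, we can therefore test in polynomial time
  whether a given nonzero polynomial $u$ divides $v$, and compute the
  quotient if it does. Indeed, long division produces the terms of $v/u$
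  one at a time in lexicographic order. We reject if the leading term of
  a remainder is not divisible by that of $u$, or if the remainder is
  still nonzero after $M$ steps. All divisions below are of this kind.

  Next we choose $w_1,\ldots,w_{n-1}\in\{0,\ldots,M^2\}$ such that
  \[
    \pi\colon\ZZ^n\to\ZZ^2,\qquad
    a\mapsto(w_1a_1+\cdots+w_{n-1}a_{n-1},\,a_n)
  \]
  is injective on $\Sigma$. To do so, choose the $w_i$ in turn so that
  $w_1a_1+\cdots+w_ia_i$ separates any two points of $\Sigma$ that
  differ in their first $i$ coordinates. Each pair of points rules out
  at most one value of $w_i$.

  We also write $\pi$ for the ring homomorphism to $K[t,y]$ that sends
  $x_i$ to $t^{w_i}$ for $i<n$ and fixes $y$. The support of a factor of
  $P$ has a translate in $\Sigma$, so $\pi$ keeps its terms apart. In
  particular, $\pi$ preserves the degree in $y$ of every factor of $P$.

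  The polynomial $\pi(f)$ has degree at most $ndM^2$, and we factor it
  by \cite{Len85}. From the result we list the monic factors $D$ of
  $\pi(f)$ in $K(t)[y]$, of which there are at most $2^d$. By Gauss's
  lemma, each $E_D:=\pi(\lc f)\,D$ lies in $K[t,y]$.
  \medskip

  \noindent{\bf Part 2: recovering the factors.}
  For each $D$, fix an exponent $e_D$ of $E_D$. For each $a_0\in\Sigma$,
  form the polynomial
  \[
    \sum_{a\in\Sigma}
    \bigl(\text{coefficient of $E_D$ at } e_D+\pi(a-a_0)\bigr)\,x^a,
  \]
  which is nonzero, and remove its largest monomial factor. Discard the
  result unless it divides $P$. Otherwise, divide it by the irreducible
  factors of $\lc(f)$ as often as possible. If what remains is
  nonconstant and divides $f$, call it a \emph{candidate}. This produces
  at most $2^dM$ candidates.

  We claim that every irreducible factor $g$ of $f$ that involves $y$
  and is not a scalar multiple of $y$ is, up to a scalar, a candidate.
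  Write $f=gh$ and $G:=\lc(h)\,g$. Then $G$ divides $P$, and
  $\pi(G)=E_D$ for $D=\pi(g)/\pi(\lc g)$. Choose $\tau\in\ZZ^n$ with
  $\tau+\supp G\subseteq\Sigma$. Let $a'$ be the exponent of $G$ with
  $\pi(a')=e_D$, and take $a_0:=\tau+a'$. Since $\pi$ is injective on
  $\Sigma$, the displayed polynomial equals $x^\tau G$. After removal of
  its monomial factor it divides $P$. As $\lc(h)$ divides $\lc(f)$, the
  subsequent divisions leave a scalar multiple of $g$. This proves the
  claim.

  Conversely, an irreducible factor of a candidate divides $f$, does not
  divide $\lc(f)$, and is not a scalar multiple of $y$. It therefore
  involves $y$, and by the claim it is itself a candidate up to a
  scalar. So a candidate is irreducible exactly when no candidate of
  smaller degree in $y$ divides it, and we can test this.

  Up to scalars, each remaining irreducible factor of $f$ is either $y$
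  or an irreducible factor of $\lc(f)$. Trial division finds these, and
  it also finds all multiplicities.
\end{proof}

\section{Characteristic zero}
\label{sec:zero}

Let $K$ now have characteristic zero. Reduction modulo a prime bounds
the number of those terms of a factor that survive the reduction.

\begin{cor}\label{cor:Zero}
  Let $f\in K[x_1,\ldots,x_n]$ be nonzero, with $s$ terms and of
  individual degree at most $d$, and let $g$ be a factor of $f$. Let $v$
  be a valuation on $K$ that extends the $p$-adic valuation on $\QQ$.
  Then at most $s^{\mu(d,p)}$ coefficients of $g$ have minimal
  valuation. In particular:
  \begin{enumerate}
  \item if all nonzero coefficients of $g$ are roots of unity, then
    $\|g\|\leq s^{\mu(d,2)}$;
  \item if all coefficients of $g$ are integers of absolute value less
    than $p$, then $\|g\|\leq s^{\mu(d,p)}$.
  \end{enumerate}
\end{cor}

\begin{proof}
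  Write $f=gh$, and rescale $g$, $h$ and $f$ so that the coefficients of
  $g$ and those of $h$ both have minimal valuation zero. The reductions
  $\bar g$ and $\bar h$ over the residue field are then nonzero. Hence
  $\bar f=\bar g\bar h$ is nonzero, and it has at most $s$ terms and
  individual degree at most $d$. The residue field has characteristic
  $p$, so Theorem~\ref{thm:Factors} gives
  $\|\bar g\|\leq s^{\mu(d,p)}$. This is the first assertion. For the
  special cases, recall that every valuation on $\QQ$ extends to $K$,
  and note that all nonzero coefficients of $g$ have valuation zero.
\end{proof}

This falls short of the conjecture in characteristic zero, since most
coefficients of a factor might vanish modulo every small prime. An
exponent in Theorem~\ref{thm:Factors} that is independent of $p$ would
suffice. Indeed, the nonzero coefficients of $g$ and $h$, together with
their inverses, generate a ring that has a finite residue field, and
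reduction to that field keeps every term of $g$ and $h$. Our proof does
not give such an exponent, because in \eqref{eq:Average} only one of the
$p$ summands moves towards $A_0$. Whether the dependence on $p$ is
necessary remains open.

\end{document}
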